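\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}{Assumption}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\iu}{\mathrm{i}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\inner}[2]{\langle #1, #2 \rangle}

\title{No quantum speedup for finding critical points\\and escaping saddles in high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

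\begin{document}
\maketitle

\begin{abstract}
Let $f \colon \R^d \to \R$ have Lipschitz continuous gradient and Hessian, and let it be accessed through values, gradients and Hessian-vector products.
Classical algorithms find a point with gradient norm at most $\epsilon$ in $O(\epsilon^{-7/4})$ queries.
With randomization, they leave a saddle point of condition number $\kappa$ in $O(\sqrt{\kappa}\log d)$ queries, where deterministic ones need $\Omega(d)$.

We prove that quantum algorithms improve neither bound, at any precision, once the dimension is polynomially large.
In particular, the quantum complexity of finding an approximate second-order critical point is $\epsilon^{-7/4}$ up to a logarithmic factor.
The previous quantum lower bound was $\epsilon^{-3/2}$.

The proofs rest on a polynomial method for matrix-vector queries.
The matrix is a weighted sum of Gaussian rank-one terms.
After deleting two terms of weight $t$, certain statistics of any algorithm are exactly polynomials of low degree in $t$.
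\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We study how much information is needed to make progress on the problem
\[
  \min_{x \in \R^d} f(x),
\]
where $f$ is possibly non-convex, with an $L_G$-Lipschitz gradient and an $L_H$-Lipschitz Hessian.
One query at $(x,u)$ returns $f(x)$, $\nabla f(x)$ and $\nabla^2 f(x)u$.
A method that seeks local minimizers has two tasks, with the following classical costs.
\begin{enumerate}
  \item \emph{Making the gradient small.}
  If $f(0) - \inf f \le \Delta$, a point with $\|\nabla f(x)\| \le \epsilon$ can be found in $O(\Delta L_G^{1/2} L_H^{1/4}\epsilon^{-7/4})$ queries~\cite{LiLin}.
  \item \emph{Leaving saddle points.}
  If the Hessian has an eigenvalue below $-\mu$, randomized Lanczos finds a direction of negative curvature in $O(\sqrt{L_G/\mu}\,\log d)$ queries~\cite{KW}.
\end{enumerate}
Dragomir, Jiang, Sun and Boumal~\cite{DJSB} recently gave a practical trust-region method that performs both tasks.
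They also showed how much the model of computation matters: the second task takes $\Omega(d)$ queries without random bits.
It is natural to ask whether the two costs above belong to the problem itself, or whether a stronger model would lower them again.

Querying in superposition is the obvious candidate.
It extracts a whole gradient from a constant number of function values~\cite{Jordan}, and it has been used to reduce the dimension dependence of perturbed gradient methods~\cite{ZLL}.
To our knowledge, the best quantum lower bound for the first task has order $\epsilon^{-3/2}$~\cite{ZhangLi}, and no quantum lower bound of order $\log d$ was available for the second.

We show that \emph{both classical costs are optimal for quantum algorithms}, up to absolute constants (Theorems~\ref{thm:main} and~\ref{thm:saddle}).

\subsection{Why the usual arguments do not apply}

Quantum lower bounds in optimization usually hide the unexplored part of $f$ exactly: the answer to a typical query does not depend on it.
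Here, that mechanism can only hide curvature of order $\sqrt{L_H\epsilon}$, because the Hessian varies slowly.
A hard function must also have curvature of order $L_G$, and that part is visible from the first query on.

Classical proofs handle the visible part by conditioning on past queries and rotating the subspace orthogonal to them.
A quantum algorithm leaves no list of past queries to condition on.
We replace conditioning by an algebraic identity (Lemma~\ref{lem:poly}).

\subsection{Limitations}

Theorem~\ref{thm:main} needs a dimension that is polynomial in the number of queries, with a very large exponent that we did not optimize.

For second-order critical points, we prove $\epsilon^{-7/4}$ and $\log d$ as separate lower bounds.
Known algorithms pay their product, so a logarithmic gap remains.

We count queries only.
Nothing here excludes quantum gains in arithmetic cost, or with other oracles such as function values alone.

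\subsection{Outline of the paper}

Section~\ref{s:model} defines the model.
Section~\ref{s:main} states the theorems and sketches the proofs.
Section~\ref{s:lemmas} holds the polynomial identity, from which Section~\ref{s:saddle} derives the saddle bound.
Section~\ref{s:linear} proves a lower bound for linear systems after preprocessing, and Section~\ref{s:global} chains such systems.

\subsection{Related work}

\paragraph{Classical bounds.}
Rates of order $\epsilon^{-7/4}$, up to logarithms and with second-order guarantees, appear in~\cite{Agarwal,CDHS18,JNJ}.
Carmon, Duchi, Hinder and Sidford~\cite{CDHS1,CDHS2} proved lower bounds of order $\epsilon^{-3/2}$ for randomized methods and $\epsilon^{-12/7}$ for deterministic first-order methods.
Zhou~\cite{Zhou} raised the latter to $\epsilon^{-7/4}$, and this was extended to randomized algorithms in~\cite{ZWZ,ZSS}.
These are the results closest to Theorem~\ref{thm:main}.
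Our hard function borrows the gated chain of~\cite{CDHS1} and the idea of~\cite{Zhou} of making each link costly.

\paragraph{Matrix-vector lower bounds.}
The classical counterpart of Theorem~\ref{thm:saddle}, for eigenvectors, is due to Simchowitz, El Alaoui and Recht~\cite{SER}.
Other proofs reduce to block Krylov methods and place eigenvalues of high multiplicity at Chebyshev nodes~\cite{Chewi,BN,DEM}.
We use similar spectra.

\paragraph{Quantum lower bounds.}
We use the hybrid argument of~\cite{BBBV}, as do~\cite{GKNS,ZhangLi}, and a variant of the polynomial method~\cite{Beals}.
Childs, Hung and Li~\cite{CHL} exploited, over finite fields, the fact that few matrix-vector queries involve only low-rank frequencies.
We recall that this fact has also been combined with determinants over the reals, for bounds linear in the dimension, and we claim no novelty for it.
Reusing a quantum state across challenges goes back to Marriott and Watrous~\cite{MW}; see~\cite{Liu} for its use against preprocessing.

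\subsection{Notation}

Norms are Euclidean or operator norms, logarithms are natural, and $[m] = \{1,\dots,m\}$.
We write $(N)_h = N(N-1)\cdots(N-h+1)$ and $\iu = \sqrt{-1}$.
The letters $c$ and $C$ denote positive absolute constants.

\section{The oracle model}\label{s:model}

\begin{definition}
A quantum algorithm chooses a finite set $\mathcal Q \subset \R^d\times\R^d$, a separable Hilbert space $\mathcal W$, and a Borel map $\mathrm{Enc}$ that assigns a unitary operator on $\mathcal W$ to each query and answer.
Its oracle is the following unitary operator on $\mathbb C^{\mathcal Q}\otimes\mathcal W$:
\[
  O_f = \sum_{(x,u)\in\mathcal Q} |x,u\rangle\langle x,u| \otimes \mathrm{Enc}\big(x,u;\, f(x),\nabla f(x),\nabla^2 f(x)u\big).
\]
With $T$ queries, it applies $T$ copies of $O_f$, interleaved with fixed unitaries, to a fixed unit vector.
It then measures the query register and outputs $x$.
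\end{definition}

This covers bit oracles of any precision, phase oracles, and exact real answers written in continuous registers.
It also covers controlled and inverse queries, and randomized algorithms that round their queries to a grid.
Our bounds do not depend on $\mathcal Q$, so that grid may be arbitrarily fine.

A \emph{query to a symmetric matrix} $B \in \R^{n\times n}$ is defined in the same way, with answer $(Bx,Bu)$.
Let $V$ be some side information.

\begin{definition}
A function of $(B,V)$ has \emph{width} $w$ if it is a finite sum of bounded Borel functions of $(BX,V)$, each with its own fixed matrix $X \in \R^{n\times w}$.
\end{definition}

Consider a product of $T$ queries to $B$ (or their adjoints) and of contractions that do not depend on $B$.
The contractions and the encodings may depend on $V$.
Expanding each query over $\mathcal Q$ shows that \emph{every matrix element of this product has width $2T$}.

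\section{Optimality of the classical rates in high dimension}\label{s:main}

\subsection{Assumptions}

\begin{assumption}\label{ass:f}
The function $f \colon \R^d\to\R$ is twice continuously differentiable.
Its gradient is $L_G$-Lipschitz, its Hessian is $L_H$-Lipschitz, and $f(0) - \inf f \le \Delta$.
\end{assumption}

Following~\cite{DJSB}, we call $f$ \emph{$\mu$-Morse} if its Hessian has no eigenvalue in $(-\mu,\mu)$ at any critical point.

\subsection{Main theorems}

There are absolute constants $c_0, C_0 > 0$ for which both statements below hold.

\begin{theorem}[Critical points]\label{thm:main}
Let $0 < \epsilon \le c_0\min(L_G^2/L_H,\ \Delta^{2/3}L_H^{1/3})$, and let
\[
  T_* = \Delta\, L_G^{1/2} L_H^{1/4}\,\epsilon^{-7/4}, \qquad d \ge T_*^{321}.
\]
Suppose that, for every $f$ satisfying Assumption~\ref{ass:f}, a quantum algorithm outputs $x$ such that $\|\nabla f(x)\|\le\epsilon$ with probability at least $1/2$.
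Then it makes at least $c_0T_*$ queries.
\end{theorem}

This matches the deterministic upper bound of~\cite{LiLin}.
The theorem applies all the more if we also require $\nabla^2 f(x) \succeq -\sqrt{L_H\epsilon}\,I$.
For that task, it matches the randomized upper bound of~\cite{CDHS18} up to a logarithmic factor.

\begin{theorem}[Saddle escape]\label{thm:saddle}
Let $0<\mu\le c_0$ and $d\ge\mu^{-8}$.
For every quantum algorithm that makes at most $\log(d)/(160\sqrt\mu)$ queries, there is a function $f$ such that:
\begin{enumerate}[label=(\roman*)]
  \item Assumption~\ref{ass:f} holds with $L_G = 2$, $L_H = C_0\mu$ and $\Delta=\mu$;
  \item $f$ is $\mu$-Morse, and its critical points are a saddle at the origin and two global minimizers in the unit ball;
  \item $\|\nabla f(x)\|$ is at least $c_0\mu$ times the distance from $x$ to the nearest critical point;
  \item the output satisfies $f(x)<f(0)$ with probability at most $6d^{-1/8}$.
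\end{enumerate}
\end{theorem}

Thus, $f$ satisfies the landscape assumptions of~\cite{DJSB} with constants independent of $d$.
Randomized Lanczos matches the bound up to a constant.

\subsection{Proof sketch}

Let $B=\sum_i t_i g_ig_i^\top$ with independent Gaussian vectors $g_i$.
In a very high dimension, the $g_i$ are nearly eigenvectors.
Each term contributes a factor $\det(I-2\iu t_iA)^{-1/2}$ to the characteristic function of $B$ at a suitably scaled frequency $A$.
Deleting two terms of weight $t$ therefore multiplies it by $\det(I-2\iu tA)$.
An algorithm with $T$ queries only sees frequencies of rank $O(T)$, for which this factor is a polynomial of degree $O(T)$ in $t$.

For \textbf{saddle escape}, it follows that the mean squared overlap of the output with a vector of weight $t$ is such a polynomial.
It is small at weights shared by many vectors.
By Chebyshev's bound, it is still small at an isolated weight nearby.

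For \textbf{critical points}, we chain $\epsilon^{-3/2}$ linear systems with condition number $\epsilon^{-1/2}$.
Each right-hand side is hidden until the previous system is solved, but the matrices are always visible.
We must therefore show that a system stays hard after many queries to its matrix.
To do so, we reuse the preprocessed state on $m$ right-hand sides, with $m$ larger than the preprocessing budget.
An $m\times m$ determinant of overlaps then gives a polynomial that is too large at $t=0$ for its degree.

\section{Supporting lemmas, old and new}\label{s:lemmas}

\subsection{Two concentration inequalities}

Let $G\in\R^{n\times N}$, $N\le n$, have independent Gaussian entries with mean zero and variance $1/n$.
Then $\E\|G\|^2\le5$, and (see~\cite{DS})
\begin{equation}\label{eq:gauss}
  \Prob\big(\text{some singular value of $G$ differs from $1$ by more than } \sqrt{N/n}+\xi\big)\le 2e^{-n\xi^2/2}.
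\end{equation}
Let $y\in\R^N$, and let $I$ be a uniformly random subset of $[N]$ of size $M$.
Then
\begin{equation}\label{eq:hoeffding}
  \Prob\Big(\Big|\sum_{i\in I}y_i-\frac MN\sum_{i=1}^N y_i\Big|>\xi\Big)\le 2(N+1)\,e^{-2\xi^2/\|y\|^2}.
\end{equation}
To see this, include each index independently with probability $M/N$ and apply Hoeffding's inequality.
Then condition on the most likely size, which is $M$.

\subsection{The polynomial identity}

Fix finitely many distinct real \emph{nodes} $t_k$.
A \emph{column} is a Gaussian vector $\zeta_i=(g_i,\eta_i)\in\R^n\times\R^m$ with mean zero and covariance $\Sigma=\mathrm{diag}(I_n/n,I_m)$, attached to a node $t(i)$.
All columns are independent.
Each node $t_k$ carries a set $I_k$ of \emph{main} columns and one \emph{spare pair} of columns.
Let $\E_k$ denote expectation when the spare pair at $t_k$ is deleted.
Summing over the columns that remain, put
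\[
  B=\sum_i t(i)\,g_ig_i^\top, \qquad V=\sum_i g_i\eta_i^\top.
\]

\begin{lemma}\label{lem:poly}
Let $\Phi(B,V)$ have width $w$.
Let $P,Q\in\R^{(n+m)\times h}$ with $0\le h\le\min_k|I_k|$.
There is a polynomial $q$ of degree at most $2w$ such that, for every $k$,
\[
  \frac{1}{(|I_k|)_h}\,\E_k\Big[\Phi(B,V)\,\det\Big(\sum_{i\in I_k}P^\top\zeta_i\zeta_i^\top Q\Big)\Big]=q(t_k).
\]
\end{lemma}

\begin{proof}
By linearity, assume that $\Phi$ is a function of $(BX,V)$ for one matrix $X$.
First let $\Phi=\exp(\iu\,\mathrm{tr}(Y^\top BX)+\iu\,\mathrm{tr}(Y'^\top V))$.
Then
\[
  \Phi=\prod_i\exp\big(\iu\,\zeta_i^\top(A_0+t(i)A_1)\zeta_i\big),
\]
where $A_0$ and $A_1$ are real and symmetric.
The only nonzero block of $A_1$ is $\frac12(XY^\top+YX^\top)$, so $A_1$ has rank at most $2w$.

The matrix $\cN(t)=\Sigma^{-1}-2\iu(A_0+tA_1)$ is invertible for real $t$.
Write $e(\zeta)=\exp(\iu\zeta^\top(A_0+tA_1)\zeta)$ and $\delta(t)=\E\, e(\zeta)$.
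Gaussian integration gives
\[
  \delta(t)^{-2}=\det(\Sigma\,\cN(t)), \qquad \E[\zeta\zeta^\top e(\zeta)]=\delta(t)\,\cN(t)^{-1}.
\]

Expand the determinant in the statement by linearity in each row.
A term vanishes if two of its rows use the same column $\zeta_i$.
There remain $(|I_k|)_h$ terms, each with independent rows.
Let $\delta_{\rm all}$ be the product of $\delta(t(i))$ over all columns, before any deletion.
The left-hand side in the statement equals
\[
  \delta_{\rm all}\,\delta(t_k)^{-2}\det(P^\top\cN(t_k)^{-1}Q)
  =(-1)^h\,\delta_{\rm all}\det(\Sigma)\,\det\begin{pmatrix}\cN(t_k)&Q\\P^\top&0\end{pmatrix}.
\]
As a function of the node, the last determinant is a polynomial of degree at most $\mathrm{rank}\,A_1\le2w$.

Now let $\Phi$ be general.
The left-hand side is the integral of $\Phi$ against a finite signed measure $\nu_k$ on the values of $(BX,V)$.
Let $(c_k)$ satisfy $\sum_kc_kp(t_k)=0$ for all polynomials $p$ of degree at most $2w$.
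We have shown that $\sum_kc_k\nu_k$ has zero Fourier transform, so it is zero.
Hence the vector $(\int\Phi\,\mathrm d\nu_k)_k$ is annihilated by all such $(c_k)$, which is the claim.
\end{proof}

\subsection{Extrapolation from a geometric mean}

Let $0<\alpha\le1/4$ and $z_0=(1-\sqrt\alpha)/(1+\sqrt\alpha)$.
Consider the probability measure on $[0,\pi]$ with density
\[
  \frac1\pi\cdot\frac{1-z_0^2}{1-2z_0\cos\theta+z_0^2}\ \ge\ \frac{\sqrt\alpha}{\pi}.
\]
Let $\omega$ be its image on $[\alpha,1]$ under $\theta\mapsto\frac{1+\alpha}2-\frac{1-\alpha}2\cos\theta$.
Cut $[\alpha,1]$ into $K$ consecutive intervals of $\omega$-mass $1/K$, and call their right endpoints $t_1,\dots,t_K$.

\begin{lemma}\label{lem:jensen}
Let $q$ be a complex polynomial of degree at most $D\ge1$, and let $K\ge2\pi D/\sqrt\alpha$.
Assume $|q(t_k)|\le\beta_k$ with $0<\beta_-\le\beta_k\le\beta_+$ for all $k\in[K]$.
Then
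\[
  \log|q(0)|\le\frac1K\sum_{k=1}^K\log\beta_k+3D\sqrt\alpha+\frac{2D}K\log\frac{2\beta_+}{\beta_-}.
\]
\end{lemma}

\begin{proof}
The function $z^Dq\big(\frac{1+\alpha}2-\frac{1-\alpha}4(z+1/z)\big)$ is a polynomial in $z$, with value $z_0^Dq(0)$ at $z_0$.
The logarithm of its modulus is subharmonic, and $\log(1/z_0)\le3\sqrt\alpha$.
Poisson's formula thus gives $\log|q(0)|\le\int\log|q|\,\mathrm d\omega+3D\sqrt\alpha$.

In the variable $\theta$, each of the $K$ intervals has length at most $1/(2D)$.
Bernstein's inequality for trigonometric polynomials then yields $|q|\le2\beta_+$ on $[\alpha,1]$.
On the real line, $|q|^2$ is a polynomial of degree at most $2D$.
Hence $u=\log\max(|q|,\beta_-)$ has at most $2D$ monotone pieces on $[\alpha,1]$, and total variation at most $2D\log(2\beta_+/\beta_-)$.
The integral $\int u\,\mathrm d\omega$ exceeds $\frac1K\sum_ku(t_k)$ by at most this variation divided by $K$.
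\end{proof}

\section{Escaping one saddle point}\label{s:saddle}

\begin{proof}[Proof of Theorem~\ref{thm:saddle}]
Adding idle queries, assume $T=\lfloor\log(d)/(160\sqrt\mu)\rfloor\ge1$.
Let $n=d$, $m=0$, $D=8T$ and $M=\lceil\sqrt d\rceil$.
Place $M$ main columns at each node $t_k=\frac12(1+\cos(k\pi/D))$, $0\le k\le D$.
Place a single main column $g_*$ at $t_*=1+6\mu$.
The hard distribution is $\E_*$, in which the spare pair at $t_*$ is deleted.
Define
\[
  f(x)=\tfrac12\inner{x}{Ax}+4\mu\big(\|x\|^2-\log(1+\|x\|^2)\big), \qquad A=(1+3\mu)I-B.
\]
A query to $f$ is a query to $B$.

\paragraph{The landscape.}
Let $G$ collect the vectors $g_i$.
For small $c_0$ there are at most $d^{5/8}$ of them.
By~\eqref{eq:gauss}, the event $\|G^\top G-I\|\le\mu/2$ has probability at least $5/6$.
On that event, $A$ has one eigenvalue $-\lambda\in[-4\mu,-2\mu]$, with unit eigenvector $e$.
Its other eigenvalues lie in $[2\mu,1+3\mu]$.

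The radial term is nonnegative.
Its second and third derivatives have norm $O(\mu)$, and its gradient is $\vartheta(x)x$ with $\vartheta(x)=8\mu\|x\|^2/(1+\|x\|^2)$.
Also $f(x)\ge2\mu\|x\|^2-4\mu\log(1+\|x\|^2)\ge-\mu$.
This proves (i) and shows that $f$ is coercive.

The critical points solve $Ax=-\vartheta(x)x$.
They are $0$ and $\pm\sqrt s\,e$, with $s=\lambda/(8\mu-\lambda)\in[1/3,1]$.
At the last two, the Hessian is $A+\lambda I+16\mu s(1+s)^{-2}ee^\top\succeq3\mu I$.
This proves (ii).

For (iii), write $x=\xi e+x_\perp$.
The component of $\nabla f(x)$ orthogonal to $e$ has norm at least $2\mu\|x_\perp\|$.
The component along $e$ is within $C\mu\|x_\perp\|$ of $(8\mu-\lambda)\,\xi(\xi^2-s)/(1+\xi^2)$.
The latter has absolute value at least $c\mu\min(|\xi|,\big||\xi|-\sqrt s\big|)$.
Combining the two components gives (iii).

\paragraph{The algorithm.}
Let $z$ be the output divided by its norm, with $z=0$ if the output is zero.
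The probability of each value of $z$ is a function of $B$ of width $4T$.
Apply Lemma~\ref{lem:poly} to it with $P=Q=z$, and sum over $z$.
We get a polynomial $q$ of degree at most $D$ with
\[
  q(t_*)=\E_*\inner{z}{g_*}^2, \qquad 0\le q(t_k)=\frac1M\,\E_k\sum_{i\in I_k}\inner{z}{g_i}^2\le\frac5M.
\]
The Lagrange basis polynomials of the nodes $t_0,\dots,t_D$ alternate in sign at $t_*$.
Their absolute values there thus sum to the Chebyshev value $\cosh(D\,\mathrm{arccosh}(2t_*-1))$.
Therefore
\[
  \E_*\inner{z}{g_*}^2\le\frac5M\,e^{D\sqrt{24\mu}}\le5d^{-1/4}.
\]
If $f(x)<f(0)=0$, then $\inner{z}{Bz}>1+3\mu$.
On the event above, $\|B-t_*g_*g_*^\top\|\le1+\mu$, so this forces $\inner{z}{g_*}^2\ge\mu$.
By Markov's inequality, the event and the escape occur together with probability at most $5d^{-1/4}/\mu\le5d^{-1/8}$.
Some instance in the event therefore satisfies (iv).
\end{proof}

\section{Linear systems remain hard after preprocessing}\label{s:linear}

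Throughout this section, $S$ is an integer larger than an absolute constant, and $S^{-1/2}\le\alpha\le10^{-4}$.
Asymptotic notation refers to $S\to\infty$, uniformly in $\alpha$ and in the algorithm.
Set
\begin{gather*}
  r=\big\lfloor 1/(100\sqrt\alpha)\big\rfloor, \qquad \gamma=\alpha/100, \qquad \tau=S^{-3},\\
  m=2S, \qquad K=S^2, \qquad J=S^5, \qquad M=S^{65}, \qquad n=S^{80}.
\end{gather*}

\subsection{The instance}

The nodes are $t_0=0$ and the points $t_1,\dots,t_K$ of Lemma~\ref{lem:jensen}.
Node $t_k$ carries a set $I_k$ of $N_k$ main columns, where
\[
  N_0=K(J+1)M, \qquad N_k=(J+1)M \quad (k\ge1).
\]
Each node also carries $J$ spare pairs, numbered $1,\dots,J$.
A \emph{pattern} $\bk\in\{0,\dots,K\}^J$ deletes, for each $j$, the $j$th spare pair at the node $t_{k_j}$.
Summing over the columns that remain, define for $b\in[m]$
\[
  B=\sum_it(i)\,g_ig_i^\top, \qquad v_b=\frac1{\sqrt{N_0}}\sum_i\eta_{i,b}\,g_i, \qquad u_b=\frac1{\sqrt{N_0}}\sum_{i\in I_0}\eta_{i,b}\,g_i.
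\]
The \emph{hard instance} is $(B,v_1)$ under the pattern $\mathbf 0$.
The other patterns and right-hand sides only serve in the proof.

Let $G$ collect the vectors $g_i$ that remain; there are at most $5S^{72}$ of them.
Let $\cG$ be the event that
\[
  \|G^\top G-I\|\le\frac1S, \qquad \max_{i,b}|\eta_{i,b}|\le S^{12}, \qquad \max_k\Big\|\frac1{N_k}\sum_{i\in I_k}\eta_i\eta_i^\top-I\Big\|\le\frac1S.
\]
By~\eqref{eq:gauss} and the Gaussian tail bound, $\Prob(\cG^c)\le\exp(-S^{23})$ under every pattern.

\begin{lemma}\label{lem:instance}
Let $x^*=(I+B/\gamma)^{-1}v_1$.
Under the pattern $\mathbf0$ and on $\cG$, we have $0\preceq B\preceq2I$ and $\|v_1\|\le3/2$.
Moreover, $\|x-x^*\|\le1/20$ implies $\inner{x/\|x\|}{u_1}\ge0.995$.
\end{lemma}

\begin{proof}
Replace $G$ by $G(G^\top G)^{-1/2}$, which has orthonormal columns.
This changes $B$, $v_1$ and $u_1$ by $O(1/S)$, and $x^*$ by $O(1/(\gamma S))=o(1)$.
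After the replacement, $\|B\|\le1$, the vector $u_1$ is in the kernel of $B$, and $v_1-u_1$ is in the span of eigenvectors with eigenvalue at least $\alpha$.
Both vectors have norm $1+o(1)$.
Hence $\|v_1\|=\sqrt2+o(1)$ and $\|x^*-u_1\|\le0.01+o(1)$.
Finally, $\|x-u_1\|\le0.07$ implies $\inner{x/\|x\|}{u_1}\ge(\|u_1\|^2-0.07^2)^{1/2}\ge0.995$.
\end{proof}

A \emph{two-phase algorithm} first prepares a unit vector $\psi=\psi(B)$ with at most $S$ queries to $B$.
It then receives $v$ and applies a unitary $U(B,v)$ made of at most $r$ queries to $B$.
The gates and encodings of this second phase may depend on $v$.
It ends with a fixed projective measurement $(\mathsf P_z)$, indexed by finitely many vectors $z$ in the unit ball of $\R^n$.

\begin{proposition}\label{prop:stage}
On the hard instance, every two-phase algorithm has $\Prob(\inner{z}{u_1}\ge0.995)\le1/S$.
\end{proposition}

The rest of this section proves the proposition.
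For contradiction, we fix an algorithm whose success probability exceeds $1/S$.

\subsection{Profiles and amplitudes}

Independently of the columns, choose in each $I_k$ uniformly random disjoint subsets $I_k^0,\dots,I_k^J$ of size $M$.
We call this choice the \emph{grouping}, and we call $\bigcup_kI_k^j$ \emph{group $j$}.
The algorithm does not depend on the grouping.
For $\|z\|\le1$, define the \emph{profiles}
\[
  H^j_{k,b}(z)=\frac{\sqrt{N_0}}M\sum_{i\in I_k^j}\eta_{i,b}\inner{z}{g_i}, \qquad
  \bar H_{k,b}(z)=\frac{\sqrt{N_0}}{N_k}\sum_{i\in I_k}\eta_{i,b}\inner{z}{g_i}.
\]
Note that $\bar H_{0,b}(z)=\inner{z}{u_b}$.
On $\cG$, the matrix with columns $N_k^{-1/2}\sum_{i\in I_k}\eta_{i,b}g_i$, indexed by $(k,b)$, has norm at most $1+1/S$.
Therefore
\begin{equation}\label{eq:bessel}
  \sum_b\bar H_{0,b}(z)^2+\frac1K\sum_{k\ge1}\sum_b\bar H_{k,b}(z)^2\le(1+1/S)^2.
\end{equation}

Let $\Omega$ be the random set of vectors $z$ such that $|H^j_{k,b}(z)-\bar H_{k,b}(z)|\le\tau/4$ for all $j,k,b$.
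Fix the columns in $\cG$, and fix $z$.
Apply~\eqref{eq:hoeffding} with $y_i=\eta_{i,b}\inner{z}{g_i}$ and $\xi=\tau M/(4\sqrt{N_0})$.
Here $\|y\|^2\le2S^{24}$ and $\xi^2\ge S^{52}/32$, so a union bound gives
\begin{equation}\label{eq:omega}
  \Prob_{\rm grouping}(z\notin\Omega)\le\exp(-S^{23}).
\end{equation}
On $\cG$ and for $z\in\Omega$, all profiles lie in $[-2S,2S]$, by~\eqref{eq:bessel}.

Now run the second phase on $v_1,\dots,v_m$ in turn, undoing it each time.
Let $U_a=U(B,v_a)$, and for a function $\phi$ of $z$ let
\[
  \Lambda_a(\phi)=\sum_z\phi(z)\,U_a^*\mathsf P_zU_a, \qquad\text{so that}\qquad \|\Lambda_a(\phi)\|\le\max_z|\phi(z)|.
\]
For \emph{weights} $\phi_1,\dots,\phi_m$, which may depend on the columns and on the grouping, define the \emph{amplitude} under the pattern $\bk$:
\[
  \cA_\bk\Big[\prod_a\phi_a(z_a)\Big]=\E\,\inner{\psi}{\Lambda_m(\phi_m)\cdots\Lambda_1(\phi_1)\psi}.
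\]
This extends linearly to all functions of $(z_1,\dots,z_m)$.
Since $\Lambda_a(1)=I$, trailing weights equal to $1$ can be omitted.

Call a weight \emph{moderate} if it is a polynomial in the profiles $H^j_{k,b}(z)$, with degree at most $S^{19}$ and with fixed coefficients whose absolute values sum to at most $\exp(S^{19})$.
The next lemma says that such weights reveal too little about the grouping to defeat~\eqref{eq:omega}.

\begin{lemma}\label{lem:truncate}
For every pattern, every $m'\le m$ and all moderate weights $\phi_1,\dots,\phi_{m'}$,
\[
  \Big|\cA_\bk\Big[\prod_{a\le m'}\phi_a(z_a)\Big]-\cA_\bk\Big[\one_\cG\prod_{a\le m'}(\one_\Omega\phi_a)(z_a)\Big]\Big|\le\exp(-S^{22}).
\]
\end{lemma}

\begin{proof}
Let $\Xi=1+\sum_{i,b}|\eta_{i,b}|\,\|g_i\|$.
Each profile is a linear combination of the indicators $\one[i\in I_k^j]$.
Its coefficients do not depend on the grouping, and their suprema over $z$ sum to at most $\Xi$.
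Hence $\prod_a\max_z|\phi_a|\le(e\,\Xi)^{2S^{20}}$.

We have $\Xi\le S^{90}$ on $\cG$, and $(\E\,\Xi^p)^{1/p}\le S^{90}p$ for $p\ge1$.
So $(e\,\Xi)^{2S^{20}}$ is at most $\exp(S^{21})$, both on $\cG$ and in $L^2$.
By Cauchy--Schwarz, inserting $\one_\cG$ changes the amplitude by at most $\exp(S^{21}-S^{23}/2)$.

Fix the columns in $\cG$.
By telescoping, the remaining difference is a sum of $m'$ terms.
The $a$th one is at most $\exp(S^{21})$ times
\[
  \E_{\rm grouping}\big\|\Lambda_a(\one_{\Omega^c})\,\Lambda_{a-1}(\phi_{a-1})\cdots\Lambda_1(\phi_1)\psi\big\|.
\]
Expand $\phi_1,\dots,\phi_{a-1}$ in the indicators.
This writes $\Lambda_{a-1}(\phi_{a-1})\cdots\Lambda_1(\phi_1)\psi$ as $\sum_\iota\varepsilon_\iota\chi_\iota$, where each $\varepsilon_\iota\in\{0,1\}$ is a product of indicators.
The vectors $\chi_\iota$ do not depend on the grouping, and $\sum_\iota\|\chi_\iota\|\le\exp(S^{21})$.
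For each of them,~\eqref{eq:omega} gives
\[
  \E_{\rm grouping}\|\Lambda_a(\one_{\Omega^c})\chi_\iota\|^2=\sum_z\Prob(z\notin\Omega)\,\|\mathsf P_zU_a\chi_\iota\|^2\le\exp(-S^{23})\|\chi_\iota\|^2.
\]
The total error is at most $(m+1)\exp(2S^{21}-S^{23}/2)\le\exp(-S^{22})$.
\end{proof}

\subsection{Fixing the profiles of all the outputs}

Let $\nu=S^{15}$.
Let $\mathsf b_\theta$ be the Bernstein basis polynomials of degree $\nu$ on $[-2S,2S]$, indexed by the $\nu+1$ equally spaced points $\theta$ of that interval.
They sum to $1$.
On the interval they are binomial probabilities, so they lie in $[0,1]$, and Hoeffding's inequality gives
\begin{equation}\label{eq:window}
  |h-\theta|>\tau/2 \quad\implies\quad \mathsf b_\theta(h)\le\exp(-S^7/32)\le\exp(-S^6).
\end{equation}
Given matrices $\Theta_0,\dots,\Theta_K\in\R^{m\times m}$ with entries in this grid, define the \emph{windows}
\[
  W_a(z)=\prod_{k=0}^K\prod_{b=1}^m\mathsf b_{\Theta_k[a,b]}\big(H^0_{k,b}(z)\big), \qquad a\in[m].
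\]
They involve only group $0$.

\begin{lemma}\label{lem:cell}
The matrices $\Theta_k$ can be chosen so that $|\cA_{\mathbf0}[\prod_aW_a(z_a)]|\ge\exp(-S^{9/2})$ and, for every $a$,
\begin{equation}\label{eq:cell}
  \|\Theta_0[a,\cdot]-e_a\|^2\le0.021, \qquad \frac1K\sum_{k\ge1}\|\Theta_k[a,\cdot]\|^2\le0.021,
\end{equation}
where $e_a$ is the $a$th standard basis vector.
\end{lemma}

\begin{proof}
Let $w_a(z)=\sum_{\theta\ge0.99}\mathsf b_\theta(H^0_{0,a}(z))$, a moderate weight.
On $\cG$ and for $z\in\Omega$, we have $w_1(z)\ge0$.
If in addition $\inner{z}{u_1}\ge0.995$, then $w_1(z)\ge1/2$ by~\eqref{eq:window}.
Our assumption on the algorithm, together with~\eqref{eq:omega} and Lemma~\ref{lem:truncate} for $m'=1$, gives $\cA_{\mathbf0}[w_1(z_1)]\ge1/(3S)$.

Condition on the vectors $g_i$ and on the grouping.
Then $\psi$ is fixed, and $\Lambda_a(w_a)$ depends only on $(\eta_{i,a})_i$.
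These operators are thus independent and identically distributed, with a Hermitian mean $\Lambda$.
Since $m$ is even, Jensen's inequality gives
\[
  \cA_{\mathbf0}\Big[\prod_aw_a(z_a)\Big]=\E\inner{\psi}{\Lambda^m\psi}\ge\big(\E\inner{\psi}{\Lambda\psi}\big)^m\ge(3S)^{-m}.
\]
The product $\prod_aw_a$ is the sum of $\prod_aW_a$ over all choices with $\Theta_0[a,a]\ge0.99$ for every $a$.
There are at most $(\nu+1)^{m^2(K+1)}=\exp(O(S^4\log S))$ such choices.
One of them has the announced amplitude.

Fix that choice and an index $a$.
There must be an outcome in $\cG$ and a vector $z\in\Omega$ with $|H^0_{k,b}(z)-\Theta_k[a,b]|\le\tau/2$ for all $k,b$.
Otherwise,~\eqref{eq:window} and Lemma~\ref{lem:truncate} would bound the amplitude by $2\exp(-S^6)$.
For this $z$, we have $|\bar H_{k,b}(z)-\Theta_k[a,b]|\le\tau$.
Then~\eqref{eq:bessel} gives
\[
  \|\Theta_0[a,\cdot]\|^2+\frac1K\sum_{k\ge1}\|\Theta_k[a,\cdot]\|^2\le1+o(1).
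\]
Together with $\Theta_0[a,a]\ge0.99$, this implies~\eqref{eq:cell}.
\end{proof}

\subsection{Choosing a group}

The amplitude in Lemma~\ref{lem:cell} is tiny, so we must control errors relative to it.
This is the purpose of having many groups.

For $j\in[J]$, define the normalized errors
\[
  \mathcal E^j_k[a,b](z)=\frac{H^j_{k,b}(z)-\Theta_k[a,b]}\tau.
\]
A \emph{configuration} consists of a pattern $\bk$ and of partial maps $\pi_1,\dots,\pi_J$ from $[m]$ to $[m]$.
Its \emph{value} is $\cA_\bk[\prod_a\phi_a(z_a)]$, with the weights
\begin{equation}\label{eq:config}
  \phi_a=W_a\prod_{j\,:\,a\in\mathrm{dom}\,\pi_j}\mathcal E^j_{k_j}[a,\pi_j(a)].
\end{equation}
For $0\le j\le J$, let $\cM_j$ be the largest absolute value among configurations such that $k_{j'}=0$ and $\pi_{j'}$ is empty for all $j'>j$.

\begin{lemma}\label{lem:saturate}
There is an index $j\in[J]$ such that $0<\cM_j\le2\cM_{j-1}$.
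\end{lemma}

\begin{proof}
The sequence $\cM_j$ is nondecreasing, and $\cM_0\ge\exp(-S^{9/2})$ by Lemma~\ref{lem:cell}.
We claim that $\cM_J\le2$.
The lemma follows, because $2^J\exp(-S^{9/2})>2$.

The weights~\eqref{eq:config} have degree at most $m(K+1)\nu+J$.
Their coefficients have absolute sum at most $2^{m(K+1)\nu}(3S^4)^J$.
So they are moderate.
By Lemma~\ref{lem:truncate}, it suffices to show that $|\phi_a(z)|\le1$ on $\cG$ for $z\in\Omega$.

If $|H^0_{k,b}(z)-\Theta_k[a,b]|\le\tau/2$ for all $k,b$, then every factor in~\eqref{eq:config} is at most $1$ in absolute value, by definition of $\Omega$.
If not, then~\eqref{eq:window} gives $|\phi_a(z)|\le\exp(-S^6)(4S^4)^J\le1$.
\end{proof}

\subsection{A polynomial that cannot exist}

\begin{proof}[Proof of Proposition~\ref{prop:stage}]
Take $j$ from Lemma~\ref{lem:saturate}, and a configuration that attains $\cM_{j-1}$.
Its weights $\phi_a$ involve only the groups $0,\dots,j-1$.
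Let $\bk(k)$ be its pattern with the $j$th entry set to $k$.

Write $\Theta_0=O|\Theta_0|$ in polar form, with $O$ orthogonal, and let $Y=O/10$.
For $0\le k\le K$, define
\[
  q_k=\cA_{\bk(k)}\Big[\det\big(Y[a,b]+H^j_{k,b}(z_a)\big)_{a,b\in[m]}\ \prod_a\phi_a(z_a)\Big].
\]

\paragraph{The values lie on a polynomial.}
The determinant is a linear combination of the minors of $(H^j_{k,b}(z_a))_{a,b}$, with coefficients that do not depend on $k$.
Condition on the grouping, and on all columns except group $j$ and the $j$th spare pairs.
The conditioned columns add fixed terms to $B$ and to the $v_b$, and they determine the weights $\phi_a$.

For fixed $z_1,\dots,z_m$, the matrix element in the amplitude uses at most $2S+2mr\le3mr$ queries.
So it has width $6mr$.
Apply Lemma~\ref{lem:poly} to each minor, with the vectors $(z_a,0)$ as columns of $P$ and the vectors $(0,e_b)$ as columns of $Q$.
Since $|I_k^j|=M$ for every $k$, the normalizations do not depend on $k$.
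Summing and taking expectations, we find $q_k=q(t_k)$ for a polynomial $q$ of degree at most
\[
  D=12mr\le S^{5/4}.
\]

\paragraph{Expansion in the errors.}
Let $X_k=Y+\Theta_k$.
The matrix in the definition of $q_k$ is $X_k+\tau\mathcal E^j_k$.
Its determinant is a sum over the injective partial maps $\pi$ from $[m]$ to $[m]$.
If $\pi$ has domain $A$, its term is
\[
  \pm\,\tau^{|A|}\,\det X_k[A^c,\pi(A)^c]\ \prod_{a\in A}\mathcal E^j_k[a,\pi(a)](z_a).
\]
Multiplying the last product by $\prod_a\phi_a$ gives the weights of the configuration with $(k_j,\pi_j)=(k,\pi)$.
Its value is at most $\cM_j\le2\cM_{j-1}$ in absolute value.
For $k=0$ and empty $\pi$, the absolute value is exactly $\cM_{j-1}$.

\paragraph{The polynomial is large at zero.}
Let $\sigma_1,\dots,\sigma_m$ be the singular values of $\Theta_0$.
By~\eqref{eq:cell}, $\sum_a(\sigma_a-1)^2\le\|\Theta_0-I\|_{\rm F}^2\le0.021m$.
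So at most $0.084m$ of them are below $1/2$.
The singular values of $X_0$ are $\sigma_a+0.1$, whence
\[
  |\det X_0|\ge0.6^m\,6^{-0.084m}\ge2^{-m}, \qquad \|X_0^{-1}\|\le10.
\]
By Jacobi's formula for complementary minors, $|\det X_0[A^c,\pi(A)^c]|\le10^{|A|}|\det X_0|$.
The coefficients of the nonempty maps thus have absolute sum at most
\[
  |\det X_0|\big((1+10m\tau)^m-1\big)\le|\det X_0|/4.
\]
It follows that $|q(0)|\ge2^{-m-1}\cM_{j-1}$.

\paragraph{The polynomial is small at the other nodes.}
By Hadamard's inequality, the coefficients of all the maps have absolute sum at most
\[
  \prod_a\big(\|X_k[a,\cdot]\|+m\tau\big)\le\prod_a\big(0.101+\|\Theta_k[a,\cdot]\|\big)=:\beta_k.
\]
So $|q(t_k)|\le2\cM_{j-1}\beta_k$.
By~\eqref{eq:cell}, we have $10^{-m}\le\beta_k\le(2S)^m$ for $k\ge1$.
By concavity of the logarithm and Cauchy--Schwarz,
\[
  \frac1K\sum_{k\ge1}\log\beta_k\le m\log\big(0.101+\sqrt{0.021}\big)\le-m\log4.
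\]

\paragraph{Conclusion.}
We have $K\ge2\pi D/\sqrt\alpha$, so Lemma~\ref{lem:jensen} applies to $q/(2\cM_{j-1})$.
Its last term is $O(mS^{-3/4}\log S)=o(m)$, and $3D\sqrt\alpha\le0.36m$.
We obtain
\[
  -(m+2)\log2\le-m\log4+0.36m+o(m).
\]
This is false for large $S$, since $\log2>0.69$.
\end{proof}

\section{Global complexity in terms of oracle calls}\label{s:global}

We now chain $\ell$ independent copies $(B_s,v_s)$, $s\in[\ell]$, of the hard instance.
In this section, $v_s$ denotes the right-hand side of copy $s$.
Let $x_s^*=(I+B_s/\gamma)^{-1}v_s$.

\subsection{The hard function}

Fix two smooth functions on $\R$.
The first, $\chi$, is nonincreasing, equals $1$ up to $40^{-2}$, and equals $0$ from $20^{-2}$ on.
The second, $\varphi$, is nonnegative, has a compactly supported derivative, and satisfies $\varphi'=1$ on $[-3,3]$ and $|\varphi''|\le1/5$.
Define the \emph{gates} $\Psi_0=1$ and $\Psi_s(x)=\chi(\|x_s-x_s^*\|^2)$.
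For $x=(x_1,\dots,x_\ell)\in\R^{\ell n}$, let
\[
  F(x)=\sum_{s=1}^\ell\Big(\tfrac12\inner{x_s}{(I+B_s/\gamma)x_s}-\Psi_{s-1}(x)\,\varphi(\inner{v_s}{x_s})\Big).
\]

\begin{lemma}\label{lem:chain}
Suppose that $\cG$ holds for every copy.
There is an absolute constant $C_1\ge1$ such that
\[
  F(0)-\inf F\le C_1\ell, \qquad \|\nabla^2F\|\le C_1/\gamma, \qquad \|\nabla^3F\|\le C_1.
\]
Moreover, $\|\nabla F(x)\|\le1/80$ implies $\|x_\ell-x_\ell^*\|\le1/40$.
\end{lemma}

\begin{proof}
We have $F(0)\le0$ and $F\ge-\ell\sup\varphi$.
By Lemma~\ref{lem:instance}, $\|B_s\|\le2$ and $\|v_s\|\le3/2$.
So each gated term has derivatives of every order bounded independently of the dimension.
The terms with even $s$ involve disjoint blocks of variables, and so do those with odd $s$.
The bounds on $\nabla^2F$ and $\nabla^3F$ follow.

The function $h_s(y)=\frac12\inner{y}{(I+B_s/\gamma)y}-\varphi(\inner{v_s}{y})$ is $\frac12$-strongly convex.
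Its minimizer is $x_s^*$, because $|\inner{v_s}{x_s^*}|\le3$.
Suppose that some block has $\|x_s-x_s^*\|>1/40$, and let $s$ be the first one.
Then $\Psi_{s-1}(x)=1$.
The gradient of $F$ in block $s$ is thus $\nabla h_s(x_s)$ plus a contribution from the gate $\Psi_s$, which is absent if $s=\ell$.
Since $\chi'\le0$ and $\varphi\ge0$, that contribution is a nonnegative multiple of $x_s-x_s^*$.
Hence
\[
  \inner{\nabla_{x_s}F(x)}{x_s-x_s^*}\ge\tfrac12\|x_s-x_s^*\|^2,
\]
and $\|\nabla F(x)\|>1/80$.
\end{proof}

\subsection{Each link costs $r$ queries}

\begin{lemma}\label{lem:hybrid}
Let $\ell$ exceed an absolute constant, let $T=\ell r$, and take $S=T^4$.
For every quantum algorithm with $T$ queries, there is an instance satisfying $\cG$ for every copy on which the output has $\|\nabla F(x)\|\le1/80$ with probability less than $1/2$.
\end{lemma}

\begin{proof}
The condition $\alpha\ge S^{-1/2}$ of Section~\ref{s:linear} holds, because $1/\alpha\le(200r)^2\le T^2$.

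Let $F_s$ be $F$ with the gates $\Psi_s,\Psi_{s+1},\dots$ replaced by zero.
Split the queries into $\ell$ consecutive rounds of $r$ queries.
In the \emph{reference run}, round $s$ uses the oracle of $F_s$ instead of that of $F$.
The two oracles agree at $x$ unless
\begin{equation}\label{eq:hit}
  \|x_{s'}-x_{s'}^*\|\le1/20 \quad\text{for some } s'\ge s.
\end{equation}

Fix $s'$ and condition on all the other copies.
For $s<s'$, the function $F_s$ does not involve $v_{s'}$.
For $s\le s'$, it involves $B_{s'}$ only through the quadratic term.
Stop the reference run at any time up to the end of round $s'$, measure the query register, and normalize $x_{s'}$.
This is a two-phase algorithm for copy $s'$.
By Lemma~\ref{lem:instance} and Proposition~\ref{prop:stage}, the measured point has $\|x_{s'}-x_{s'}^*\|\le1/20$ with probability at most $1/S+\Prob(\cG^c)\le2/S$.

Consequently, just before any query of round $s$, the component of the reference state on which~\eqref{eq:hit} holds has expected norm at most $\sqrt{2\ell/S}$.
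Changing that query from $F_s$ to $F$ moves the state by at most twice this norm.
Change the queries one at a time, starting from the last.
The final states of the true run and of the reference run are then at expected distance at most $2T\sqrt{2\ell/S}$.

The component of the final reference state on which $\|x_\ell-x_\ell^*\|\le1/40$ also has expected norm at most $\sqrt{2\ell/S}$.
So the true run outputs such a point with probability at most
\[
  (2T+1)\sqrt{2\ell/S}\le3\sqrt{2/T}\le1/4.
\]
All copies satisfy $\cG$ with probability at least $3/4$.
Conclude with Lemma~\ref{lem:chain}.
\end{proof}

\subsection{Scaling}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $f(x)=\lambda\rho^2F(x/\rho)$, with
\[
  \lambda=\sqrt{\frac{80\epsilon L_H}{C_1}}, \qquad \rho=\frac{80\epsilon}\lambda, \qquad \gamma=\frac{C_1\lambda}{L_G}, \qquad \ell=\Big\lfloor\frac\Delta{C_1\lambda\rho^2}\Big\rfloor.
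\]
For small $c_0$, the condition on $\epsilon$ ensures that $\alpha=100\gamma\le10^{-4}$ and that $\ell$ is large enough for Lemma~\ref{lem:hybrid}.
By Lemma~\ref{lem:chain}, $f$ satisfies Assumption~\ref{ass:f} whenever $\cG$ holds for every copy.
Moreover, $\|\nabla f(x)\|\le\epsilon$ is equivalent to $\|\nabla F(x/\rho)\|\le1/80$.

Up to absolute constants, $\ell$ equals $\Delta L_H^{1/2}\epsilon^{-3/2}$ and $r$ equals $L_G^{1/2}(L_H\epsilon)^{-1/4}$.
The number $T=\ell r$ satisfies $cT_*\le T\le T_*$, and Lemma~\ref{lem:hybrid} shows that $T$ queries do not suffice.

The dimension is $\ell n\le T\cdot S^{80}=T^{321}$.
For larger $d$, add $\frac\lambda2\|y\|^2$ in the remaining variables $y$.
\end{proof}

\begin{remark}[Higher-order smoothness]
The proof of Lemma~\ref{lem:chain} bounds every derivative of $F$ of order $p+1\ge3$ by a constant depending only on $p$.
Suppose that the $p$th derivative of $f$, instead of its Hessian, is required to be $L_p$-Lipschitz.
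Taking $\lambda$ proportional to $L_p^{1/p}\epsilon^{1-1/p}$ gives, for small $\epsilon$ and in polynomial dimension, a quantum lower bound of order
\[
  \Delta\,L_G^{1/2}L_p^{1/(2p)}\epsilon^{-(3p+1)/(2p)}.
\]
For $p=3$, this is $\epsilon^{-5/3}$, which the classical method of~\cite{CDHS17} attains up to a logarithm.
\end{remark}

\section{Perspectives}

The main remaining question is whether quantum algorithms must pay the product $\epsilon^{-7/4}\log d$ to find a second-order critical point.
A proof along our lines would need a version of Theorem~\ref{thm:saddle} that survives preprocessing, as Proposition~\ref{prop:stage} does for linear systems.

It would also be good to lower the dimension in Theorem~\ref{thm:main}.
Most of it comes from the crude expansion in Lemma~\ref{lem:truncate}.

Finally, Lemma~\ref{lem:poly} makes no reference to optimization.
It may apply to other problems with matrix-vector queries, such as low-rank approximation and Gaussian sampling.

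\end{document}
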